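\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\pa}{\partial}
\newcommand{\ep}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\supp}{supp}

\title{Global weak solutions with local energy equality to the Prandtl and hydrostatic Navier--Stokes equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the Prandtl equations and the hydrostatic Navier--Stokes equations in two and three dimensions. For both systems we construct global weak solutions from arbitrarily large data of finite smoothness. No monotonicity, convexity or analyticity is assumed, and the pressure gradient may have any sign. The tangential velocity is continuous, the viscous dissipation is finite, and the local energy equality holds up to the wall. Every non-zero datum has infinitely many such solutions. Both results follow from one convex integration theorem for an abstract hydrostatic system.
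\end{abstract}

\section{Introduction}

The Prandtl equations govern a slightly viscous incompressible fluid in the thin layer next to a rigid wall. Let $x\in\T^n$ be the tangential variable and $y\in I$ the normal one, so that $n=1$ and $n=2$ correspond to plane and spatial flows. The operators $\nabla$ and $\diver$ act on $x$ only. The tangential velocity $u(t,x,y)\in\R^n$ and the normal velocity $v(t,x,y)\in\R$ satisfy
\begin{subequations}\label{eq:sys}
\begin{gather}
\pa_tu+\diver(u\otimes u)+\pa_y(vu)-\pa_y^2u+F=0,\label{eq:mom}\\
\diver u+\pa_yv=0,\label{eq:inc}\\
u=0,\quad v=0\quad\text{for }y\in\pa I,\qquad u|_{t=0}=u_0,\label{eq:bc}
\end{gather}
\end{subequations}
where the pressure gradient $F=F(t,x)$ does not depend on $y$. In the \emph{Prandtl equations} an outer flow $U(t,x)$ is given, and
\begin{equation}\label{eq:P}
I=(0,\infty),\qquad F=-\pa_tU-U\cdot\nabla U,\qquad \lim_{y\to\infty}u=U.
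\end{equation}
The \emph{hydrostatic Navier--Stokes equations} describe a thin channel. In that case
\begin{equation}\label{eq:H}
I=(0,1),\qquad F=\nabla p\quad\text{with an unknown }p=p(t,x).
\end{equation}
With $e(u)=\frac12|u|^2$, smooth solutions of either system obey the local energy equality
\begin{equation}\label{eq:lee}
\pa_te(u)+\diver(e(u)u)+\pa_y\big(e(u)v-u\cdot\pa_yu\big)+|\pa_yu|^2+F\cdot u=0 .
\end{equation}
This equality gives no bound on $v$ or $\nabla u$, so Leray's compactness method does not apply.

We summarize what is known. For $n=1$ and data monotone in $y$, local solutions of the Prandtl equations go back to Oleinik; see \cite{OS} and also \cite{AWXY,MW}. Xin and Zhang \cite{XZ} obtained global weak solutions for monotone data when the pressure gradient is favourable. Without monotonicity, local solutions exist for analytic data \cite{SC} and for data of Gevrey class $2$ in $x$ \cite{DG,LMY}, and global solutions exist for small analytic data \cite{PZ}. In Sobolev spaces the linearized problem is ill-posed \cite{GD,LWY}, and classical solutions can blow up \cite{EE,KVW}. The picture in the channel is similar: there is linear ill-posedness \cite{Re}, local solvability for convex Gevrey data \cite{GMV}, and global solvability for small analytic data \cite{PZZ}.

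To our knowledge, it has remained open whether a general smooth datum admits a weak solution in the energy class, even for a short time. We prove that it does, globally in time, and that the solution can be required to satisfy \eqref{eq:lee}.

Like Chiodaroli and Mich\'alek \cite{CM}, we exploit the freedom in the normal velocity. A hydrostatic system has no evolution equation for $v$, and its weak formulation is so underdetermined that one may append a further equation and still solve the enlarged system by the convex integration of De Lellis and Sz\'ekelyhidi \cite{DS}. In \cite{CM} a vertical momentum equation is appended to the inviscid primitive equations; see \cite{BMT2} for a recent general framework for geophysical models. Here we treat viscous systems and require \eqref{eq:lee}. The viscosity is overcome by almost vertical jets, in which $u$ changes little and $v$ is very large for a very short time.

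Convex integration has been applied to the Prandtl equations before. Luo and Xin \cite{LX} constructed H\"older continuous weak solutions in three dimensions. Boutros, Markfelder and Titi \cite{BMT1} proved non-uniqueness in two dimensions for generalized weak solutions, in which $vu$ is interpreted as a distribution. These works do not solve the initial value problem for general data in the energy class.

Several of our tools are borrowed. The jets are Mikado flows \cite{DaS}, concentrated as in \cite{BV,MS}. The concentration in time and its corrector are due to Cheskidov and Luo \cite{CL} and were also used in \cite{BMT1}. Cancelling an energy flux by a cubic moment of the oscillation comes from \cite{Is,DK}. What we add is a notion of subsolution with one sign condition for each vertical column, a global subsolution for every datum, and an iteration that preserves the sign condition and turns the surplus energy into viscous dissipation.

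The main results are stated in Section \ref{sec:main}. Section \ref{sec:abs} places both systems in one abstract setting. The abstract theorem is proved in Sections \ref{sec:ex} and \ref{sec:osc}, and Section \ref{sec:en} deduces the main results with their integrated energy balances. Auxiliary linear results are collected in Section \ref{sec:app}.

\section{The main results}\label{sec:main}

Throughout, $n\ge1$, $\Omega=\T^n\times I$, $Q=(0,\infty)\times\Omega$ and $Q_T=(0,T)\times\Omega$. Points of $\Gamma=(0,\infty)\times\T^n$ are denoted by $z=(t,x)$.

\begin{dfn}\label{def:weak}
Let $F\in L^1_{loc}([0,\infty)\times\T^n)$. A pair $(u,v)$ is a \emph{global weak solution} of \eqref{eq:sys} if
\begin{itemize}
\item $u$ is continuous on $[0,\infty)\times\overline\Omega$, vanishes for $y\in\pa I$ and equals $u_0$ at $t=0$;
\item $u\in L^\infty(Q_T)$ and $\pa_yu\in L^2(Q_T)$ for all $T$, and $v\in L^1_{loc}([0,\infty)\times\overline\Omega)$;
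\item \eqref{eq:mom} holds in $\mathcal D'(Q)$, and $\int_Q(u\cdot\nabla\xi+v\,\pa_y\xi)=0$ for all $\xi\in C_c^\infty(\Gamma\times\overline I)$.
\end{itemize}
It satisfies the \emph{local energy equality} if, for the same $\xi$,
\begin{equation}\label{eq:wlee}
\int_Q\Big[e(u)(\pa_t\xi+u\cdot\nabla\xi+v\,\pa_y\xi)-u\cdot\pa_yu\,\pa_y\xi-\big(|\pa_yu|^2+F\cdot u\big)\xi\Big]=0 .
\end{equation}
\end{dfn}

The test functions $\xi$ need not vanish on the wall, so neither mass nor energy crosses it. All terms are integrable up to $t=0$.

\subsection{The Prandtl equations}

\begin{thm}\label{thm:P}
Let $U\in C^\infty([0,\infty)\times\T^n;\R^n)$. Let $u_0$ and $\nabla u_0$ be continuous on $\T^n\times[0,\infty)$, with $u_0|_{y=0}=0$ and
\[
|u_0-U(0,\cdot)|+|\nabla u_0-\nabla U(0,\cdot)|\le C(1+y)^{-2}.
\]
Then \eqref{eq:sys}, \eqref{eq:P} has a global weak solution satisfying the local energy equality. The map $z\mapsto(u-U)(z,\cdot)$ is continuous from $[0,\infty)\times\T^n$ to $L^1(I)\cap C_0(\overline I)$, and
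\begin{multline}\label{eq:column}
\pa_t\int_I\big(e(u)-e(U)\big)dy+\diver\int_I\big(e(u)-e(U)\big)u\,dy\\
+\big(F+\nabla e(U)\big)\cdot\int_I(u-U)\,dy+\int_I|\pa_yu|^2dy=0
\end{multline}
in $\mathcal D'(\Gamma)$. If $u_0\not\equiv0$, then for every $T>0$ there are infinitely many such solutions that are pairwise different on $Q_T$.
\end{thm}

Equation \eqref{eq:column} is the classical energy integral relation of boundary layer theory. It excludes any anomalous supply of energy from $y=\infty$. For $U=0$ it yields
\begin{equation}\label{eq:global}
\frac12\int_\Omega|u(t)|^2+\int_{Q_t}|\pa_yu|^2=\frac12\int_\Omega|u_0|^2\qquad\text{for all }t\ge0 .
\end{equation}

\subsection{The hydrostatic Navier--Stokes equations}

\begin{thm}\label{thm:H}
Let $s>1+n/2$, and let $u_0\in H^s(\T^n;H^1_0(0,1))$ satisfy $\diver\int_0^1u_0\,dy=0$. Then \eqref{eq:sys}, \eqref{eq:H} has a global weak solution with $p\in L^2_{loc}([0,\infty);H^{s+1}(\T^n))$ that satisfies the local energy equality and \eqref{eq:global}. If $u_0\not\equiv0$, then for every $T>0$ there are infinitely many such solutions that are pairwise different on $Q_T$.
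\end{thm}

\begin{rem}
The theorems include monotone and analytic data. Hence continuity of $u$, finite dissipation and the local energy equality together do not imply weak--strong uniqueness. We obtain no more than local integrability for $v$, and we do not claim that these solutions are limits of Navier--Stokes flows.
\end{rem}

\section{Abstract hydrostatic system}\label{sec:abs}

Let $I$ be either interval, and consider \eqref{eq:sys} with a given force $F\in C(\Gamma)\cap L^1_{loc}([0,\infty)\times\T^n)$. We relax it by a shear stress $R$ with values in $\R^n$:
\begin{equation}\label{eq:rel}
\pa_tu+\diver(u\otimes u)+\pa_y(vu)-\pa_y^2u+F=\pa_yR,\qquad \diver u+\pa_yv=0 .
\end{equation}
We write $Jf(y)=\int_y^{\sup I}f\,dy'$.

\begin{dfn}\label{def:sub}
A triple $(u,v,R)$ is a \emph{subsolution} if the following hold.
\begin{enumerate}
\item[(i)] $u\in C^1(\Gamma\times\overline I)\cap C([0,\infty)\times\overline\Omega)$, the functions $v,R$ are continuous on $\Gamma\times\overline I$, and $v\in L^1_{loc}([0,\infty)\times\overline\Omega)$. For all $T$ we have $u\in L^\infty(Q_T)$ and $R,\pa_yu\in L^2(Q_T)$. Locally uniformly in $z\in\Gamma$, we have $|R|+|\pa_yu|\le C(1+y)^{-1}$.
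\item[(ii)] \eqref{eq:rel} holds in $\mathcal D'(Q)$, and $u$, $v$ vanish for $y\in\pa I$.
\item[(iii)] For each $z\in\Gamma$, either $R(z,\cdot)\equiv0$ or the \emph{production}
\[
D(z)=\int_IR\cdot\pa_yu\,dy
\]
is positive.
\end{enumerate}
\end{dfn}

Put $|\varphi|_*=\sup_{z}\big(\|\varphi(z,\cdot)\|_{L^\infty(I)}+\|\varphi(z,\cdot)\|_{L^1(I)}\big)$.

\begin{thm}\label{thm:abs}
Let $(\bar u,\bar v,\bar R)$ be a subsolution with production $\bar D$, and let $\eta>0$. Then \eqref{eq:sys} with $u_0=\bar u|_{t=0}$ has a global weak solution that satisfies the local energy equality and $|u-\bar u|_*\le\eta$. The difference $u-\bar u$ is a limit in $|\cdot|_*$ of functions in $C_c^1(Q)$ with zero mean in $y$, and in $\mathcal D'(\Gamma)$
\begin{multline}\label{eq:abscol}
\pa_t\int_I\big(e(u)-e(\bar u)\big)dy+\diver\int_I\big(e(u)u-e(\bar u)\bar u\big)dy\\
+\int_I\big(|\pa_yu|^2-|\pa_y\bar u|^2\big)dy=\bar D .
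\end{multline}
If $\bar D\not\equiv0$ on $(0,T)\times\T^n$, infinitely many such solutions are pairwise different on $Q_T$.
\end{thm}

\begin{rem}
Any eddy viscosity law $R=\nu\,\pa_yu$ with $\nu>0$ satisfies (iii). The sign in (iii) is necessary: if the conclusion holds for all $\eta$, then \eqref{eq:abscol} and lower semicontinuity of the dissipation give $\bar D\ge0$.
\end{rem}

We first construct subsolutions for the two systems and then describe how a subsolution changes under a perturbation.

\subsection{Reformulation of the Prandtl equations}\label{sec:refP}

Let $U,u_0$ be as in Theorem \ref{thm:P}. For a smooth function $\Lambda(t)\ge0$, let $w$ be the solution, given by Lemma \ref{lem:heat}, of the linear problem
\begin{equation}\label{eq:lin}
\begin{gathered}
\pa_tw+U\cdot\nabla w+w\cdot\nabla U+w\diver U+\Lambda\,\pa_y(yw)=2\pa_y^2w,\\
w|_{y=0}=-U,\qquad w|_{t=0}=u_0-U(0,\cdot).
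\end{gathered}
\end{equation}
Set $\bar u=U+w$ and $\bar v=-\int_0^y\diver\bar u\,dy'$. Since $\bar v\,\pa_yw=\pa_y(\bar vw)+w\diver\bar u$, equation \eqref{eq:rel} holds with
\[
\bar R=\pa_yw-\Lambda yw+\bar vw-J[\diver(w\otimes w)].
\]
By Lemma \ref{lem:heat}, $|\bar R-\pa_yw|\le C_T(1+y)^{-1}$ on $Q_T$, and (i), (ii) hold. Write $|\cdot|_2$ for the norm of $L^2(I)$ at a fixed $z$. Integration by parts gives
\[
\bar D=|\pa_yw|_2^2+\frac\Lambda2|w|_2^2+\frac12\int_I|w|^2\diver\bar u\,dy-\int_I(U+w)\cdot\diver(w\otimes w)\,dy .
\]
Lemma \ref{lem:heat} also gives $|\nabla w|\le C_1(t)(1+y)^{-1}$ with $C_1$ independent of $\Lambda$. The last two terms are therefore bounded by $C(t)(|w|_2^2+|U||w|_2)$. The boundary condition implies $|U|\le|w|_2+|\pa_yw|_2$. Hence
\[
\bar D\ge\tfrac12|\pa_yw|_2^2+\big(\tfrac12\Lambda-C_2(t)\big)|w|_2^2
\]
with a locally bounded $C_2$ independent of $\Lambda$. We choose $\Lambda\ge2C_2+1$. Then $\bar D(z)>0$ unless $w(z,\cdot)\equiv0$, and in that case $\bar R(z,\cdot)\equiv0$. Thus $(\bar u,\bar v,\bar R)$ is a subsolution.

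\subsection{Reformulation of the hydrostatic Navier--Stokes equations}\label{sec:refH}

Let $u_0$ be as in Theorem \ref{thm:H}, and let $(\tilde u,\tilde p)$ be the Stokes flow from Lemma \ref{lem:stokes}. For a constant $\Lambda>0$ set $\bar u=\exp(-\Lambda t)\tilde u$, $p=\exp(-\Lambda t)\tilde p$, $F=\nabla p$ and
\[
\bar v=-\int_0^y\diver\bar u\,dy',\qquad \bar R=\bar v\bar u+J[\Lambda\bar u-\diver(\bar u\otimes\bar u)].
\]
Conditions (i) and (ii) hold, and
\[
\bar D=\Lambda\int_I|\bar u|^2dy-\int_I\diver(e(\bar u)\bar u)\,dy\ge\big(\Lambda-C\sup_Q|\nabla\tilde u|\big)\int_I|\bar u|^2dy .
\]
For large $\Lambda$ we have $\bar D(z)>0$ unless $\bar u(z,\cdot)\equiv0$, and in that case $\bar R(z,\cdot)\equiv0$. We again obtain a subsolution.

\subsection{Perturbations of subsolutions}\label{sec:pert}

For a subsolution $(u,v,R)$ put
\[
\Xi=J[R\cdot\pa_yu],\qquad S=u\cdot R+\Xi,\qquad \cG=\{z\in\Gamma:D(z)>0\}.
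\]
The functions $\Xi$ and $S$ are continuous and equal $D$ at $y=0$. The set $\cG$ is open, and $R$, $\Xi$, $D$ vanish for $z\notin\cG$. By \eqref{eq:rel}, $R+\pa_yu$ is $C^1$ in $y$. Multiplying \eqref{eq:rel} by $u$, we find
\begin{equation}\label{eq:subenergy}
\pa_te(u)+\diver(e(u)u)+|\pa_yu|^2+F\cdot u=\pa_y\big(S+u\cdot\pa_yu-e(u)v\big).
\end{equation}

Let $\varphi\in C_c^1(\cG\times I;\R^n)$ have zero mean in $y$, and set $u^*=u+\varphi$ and $v^*=v+J\diver\varphi$. For a polynomial $\varrho$ on $\R^n$ define
\begin{multline*}
\cT_\varrho(u,u^*)=v^*\varrho(u^*)-v\varrho(u)\\
-J\Big[\pa_t\big(\varrho(u^*)-\varrho(u)\big)+\diver\big(\varrho(u^*)u^*-\varrho(u)u\big)\Big].
\end{multline*}
The vector $\cT_{\rm id}$ is obtained by taking the coordinate functions for $\varrho$. We also put
\[
M(u,u^*)=(M^0,M')=\int_I\big(e(u^*)-e(u),\ e(u^*)u^*-e(u)u\big)\,dy\in\R^{1+n}.
\]
Both $\cT_\varrho$ and $M$ are additive under successive perturbations. The triple $(u^*,v^*,R^*)$ satisfies (i) and (ii) if we set
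\begin{equation}\label{eq:Rstar}
R^*=R+\cT_{\rm id}(u,u^*)-\pa_y\varphi .
\end{equation}
Its energy flux and production are
\begin{align}
S^*&=S+\cT_e(u,u^*)-\pa_y\big(e(u^*)-e(u)\big)-J\big[|\pa_yu^*|^2-|\pa_yu|^2+F\cdot\varphi\big],\label{eq:Sstar}\\
D^*&=D-\pa_tM^0-\diver M'-\int_I\big(|\pa_yu^*|^2-|\pa_yu|^2\big)dy .\label{eq:Dstar}
\end{align}
Indeed, the two sides of \eqref{eq:Sstar} agree above the support of $\varphi$, and they have the same $y$-derivative by \eqref{eq:subenergy}. Setting $y=0$ gives \eqref{eq:Dstar}.

Nothing changes outside a compact subset of $\cG\times\overline I$. If $D^*>0$ on $\cG$, the new triple is therefore a subsolution with the same set $\cG$, and we call it a \emph{modification} of $(u,v,R)$. By \eqref{eq:Dstar}, for fixed $\varphi$ the perturbation $\sigma\varphi$ gives a modification whenever $|\sigma|$ is small.

\section{Existence result for the abstract hydrostatic system}\label{sec:ex}

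Fix a continuous weight $\varpi:[0,\infty)\to(0,1]$ and write
\[
\|f\|=\int_Q|f|\exp(-y)\,\varpi(t),\qquad \|f\|_2^2=\int_Q|f|^2\varpi(t).
\]
For functions of $z$ alone, $\|f\|$ means $\int_\Gamma|f|\varpi$. By (i), we can choose $\varpi$ so that
\[
\delta=\|R\|+\|\Xi\|+\|D\|
\]
is finite for the subsolution in Theorem \ref{thm:abs}, and hence for all its modifications. The letter $C_0$ denotes constants depending only on $n$.

The first lemma removes $R$ or $\Xi$. It is proved in Section \ref{sec:osc}.

\begin{lem}[Oscillatory lemma]\label{lem:osc}
Let $(u,v,R)$ be a subsolution with $\delta<\infty$, let $\eta,\ep\in(0,1)$, and let $m\in\{2,3\}$. There is a modification with
\[
|u^*-u|_*\le C_0\eta,\qquad\|\pa_y(u^*-u)\|_2\le\ep,\qquad\|D^*\|\le\|D\|+\ep
\]
and the following further properties. If $m=2$, then
\[
\|R^*\|\le\ep,\qquad\|\Xi^*\|\le\|\Xi\|+\ep,\qquad\|v^*-v\|\le C_0\eta^{-1}\|R\|+\ep .
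\]
If $m=3$, then
\[
\|\Xi^*\|\le\ep,\quad\|R^*\|\le\|R\|+C_0\eta^{-1}\|\Xi\|+\ep,\quad\|v^*-v\|\le C_0\eta^{-2}\|\Xi\|+\ep .
\]
\end{lem}

The second lemma removes $D$ by dissipating it in a thin sublayer at the wall. Fix $\omega\in C_c^\infty(0,1)$ with $\int\omega=0$ and $\int(\omega')^2=1$, and let $\mathbf e_1$ be the first coordinate vector of $\R^n$.

\begin{lem}\label{lem:burn}
Let $(u,v,R)$ be a subsolution with $\delta<\infty$, and let $\ep>0$. There is a modification with $\|\pa_y(u^*-u)\|_2^2\le\|D\|$ and
\[
|u^*-u|_*+\|v^*-v\|+\|R^*-R\|+\|\Xi^*-\Xi\|+\|D^*\|\le\ep .
\]
\end{lem}

\begin{proof}
Choose $b\in C_c^\infty(\cG)$ with $b^2<D$ on $\cG$ and $\|D-b^2\|<\ep/2$. Take $\varphi=\sigma^{1/2}b(z)\,\omega(y/\sigma)\mathbf e_1$ and let $\sigma\to0$. Then $\int_I|\pa_y\varphi|^2dy=b^2$, while $\varphi$, $\nabla_z\varphi$ and $\int_I|\pa_y\varphi|\,dy$ are uniformly $O(\sigma^{1/2})$.

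By \eqref{eq:Dstar}, $D^*\to D-b^2$ uniformly on $\supp b$, and $D^*=D$ elsewhere. So we have a modification for small $\sigma$. The function $J|\pa_y\varphi|^2$ is bounded and vanishes for $y>\sigma$. Hence \eqref{eq:Rstar} and \eqref{eq:Sstar} give $\|R^*-R\|+\|S^*-S\|\to0$. Finally, $\Xi^*-\Xi=S^*-S-u^*\cdot(R^*-R)-\varphi\cdot R$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:abs}]
Apply Lemma \ref{lem:burn}, then Lemma \ref{lem:osc} with $m=3$, and then Lemma \ref{lem:osc} with $m=2$, each with a sufficiently small tolerance. For any $\eta',\ep\in(0,1)$ this gives a modification with $\delta^*\le\ep$ and
\[
|u^*-u|_*\le\eta',\qquad\|v^*-v\|\le C_0\frac{\delta}{(\eta')^{2}}+\ep,\qquad\|\pa_y(u^*-u)\|_2\le\delta^{1/2}+\ep .
\]
Assume $\eta<1$. Start from $(\bar u,\bar v,\bar R)$ and iterate, with $\eta'=2^{-q}\eta$ and $\ep=8^{-q}$ in step $q\ge1$. All three increments are summable. We obtain subsolutions $(u_q,v_q,R_q)$ and a limit $(u,v)$ such that $|u-\bar u|_*\le\eta$ and
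\[
|u_q-u|_*+\|v_q-v\|+\|\pa_y(u_q-u)\|_2+\|R_q\|+\|\Xi_q\|+\|D_q\|\to0 .
\]
The convergence of $u_q$ is uniform, so $u$ is continuous and has the same initial and boundary values as $\bar u$. We can pass to the limit in every term of \eqref{eq:rel} and in the weak form of incompressibility. Thus $(u,v)$ is a global weak solution.

By \eqref{eq:subenergy}, the left side of \eqref{eq:wlee} for $(u_q,v_q)$ equals
\[
\int_Q(u_q\cdot R_q+\Xi_q)\,\pa_y\xi+\int_\Gamma D_q\,\xi|_{y=0}.
\]
In the channel there is no term at $y=1$, because $S_q$ vanishes there. This expression tends to zero, which proves \eqref{eq:wlee}. Identity \eqref{eq:abscol} is the limit of \eqref{eq:Dstar} for the pair $\bar u,u_q$.

Suppose now that $\cG$ meets $\{t<T\}$. Take a smooth $\varphi$ with zero mean in $y$, compact support in $(\cG\times I)\cap Q_T$ and $\sup|\varphi|=1$. If $\sigma_0>0$ is small and $\sigma_i=2^{-i}\sigma_0$, each $\bar u+\sigma_i\varphi$ defines a modification. Apply the first part of the proof to it, with $\sigma_i/4$ in place of $\eta$. The resulting solutions are pairwise different on $Q_T$. They lie within $\eta$ of $\bar u$ for small $\sigma_0$, and they satisfy \eqref{eq:abscol} by \eqref{eq:Dstar}.
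\end{proof}

\section{Proof of Lemma \ref{lem:osc}}\label{sec:osc}

We concentrate the stress on short time intervals and cancel it there by steep jets. A finite-dimensional correction then restores the moments $M$, so that the production stays positive. Since $\ep$ is arbitrary, it is enough to obtain the estimates with $C_0\eta^{-2}\ep$ in place of $\ep$.

\medskip\noindent\emph{Step 1: preparation.}
Choose $\chi\in C_c^\infty(\cG)$ with $0\le\chi<1$ and
\[
\|(1-\chi)R\|+\|(1-\chi)\Xi\|+\|(1-\chi)D\|<\ep .
\]
For $\psi_0,\dots,\psi_n\in C_c^\infty((0,1);\R^n)$ with zero mean, let $\mathbb A(u)$ be the derivative at $\alpha=0$ of $M(u,u+\sum_i\alpha_i\psi_i)$. This is the square matrix with columns
\[
\int_I\big(u\cdot\psi_i,\ (u\cdot\psi_i)u+e(u)\psi_i\big)\,dy .
\]
For $u=\omega\mathbf e_1$, the column belonging to $\psi=(\psi^1,\dots,\psi^n)$ is
\[
\int_I\big(\omega\psi^1,\ \tfrac32\omega^2\psi^1,\ \tfrac12\omega^2\psi^2,\dots,\tfrac12\omega^2\psi^n\big)\,dy .
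\]
The functions $1,\omega,\omega^2$ are linearly independent. We can therefore fix the $\psi_i$ so that $\mathbb A(\omega\mathbf e_1)$ is the identity.

For each $z$, the determinant of $\mathbb A(u+\sigma\omega\mathbf e_1)$ is then a monic polynomial of degree $2n+1$ in $\sigma$. By Fubini's theorem, for almost every $\sigma$ it is non-zero for almost every $z$. Take $\chi_0\in C_c^\infty(\cG)$ equal to $1$ on $\supp\chi$. After an arbitrarily small modification by $\sigma\chi_0\omega\mathbf e_1$, we may assume that the open set
\[
\cG'=\{z:\chi(z)>0,\ \det\mathbb A(u)(z)\ne0\}
\]
has full measure in $\{\chi>0\}$.

By (i), there is $A_0\in C_c^\infty(Q;\R^n)$ as close to $R$ in $L^2(I)$ as we wish, uniformly for $z\in\supp\chi$. Put $A=\chi A_0$, $\Xi_A=J[A\cdot\pa_yu]$ and $D_A=\Xi_A|_{y=0}$. For a close enough approximation and some $c>0$,
\begin{gather}
\|R-A\|+\|\Xi-\Xi_A\|+\|D-D_A\|<\ep,\label{eq:A1}\\
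D-D_A\ge c,\qquad D_A\ge c\chi\qquad\text{on }\supp\chi .\label{eq:A2}
\end{gather}

Let $A^{(2)}=A$ and $A^{(3)}=\Xi_A\mathbf e_1$. Approximate $A^{(m)}$ by a step function on a fine grid of disjoint open boxes $B_j\subset Q$. This gives finitely many cut-offs $a_j\in C_c^\infty(B_j\cap(\cG'\times I);[0,1])$, numbers $\kappa_j\in\R$, unit vectors $k_j\in\R^n$ and vectors $c_j\in\R^n$ such that
\begin{gather}
\Big\|A^{(m)}+\eta^m\sum_j\kappa_ja_j^mk_j\Big\|<\ep,\qquad\eta^m\sum_j|\kappa_j|\,\|a_j\|\le\|A^{(m)}\|+\ep,\label{eq:box1}\\
\sum_j\eta|\kappa_j|\,\|a_j\|\,\big(1+\sup_{B_j}|u|\big)\sup_{B_j}|u-c_j|<\ep .\label{eq:box2}
\end{gather}
For $m=3$ we take $k_j=\mathbf e_1$. Here $c_j$ is a value of $u$ in $B_j$, and \eqref{eq:box2} follows from the second bound in \eqref{eq:box1} and uniform continuity once the grid is fine enough. Let $\Gamma'\subset\cG'$ be the compact projection of $\bigcup_j\supp a_j$ onto $\Gamma$.

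\medskip\noindent\emph{Step 2: the perturbation.}
Fix $\gamma_0,\Phi_0\in C_c^\infty(0,1)$, extended by zero, with $\gamma_0\ge0$ and
\[
\int\gamma_0^m=1,\qquad\int\Phi_0=0,\qquad\int\Phi_0^2=1,\qquad\int\Phi_0^3=2(m-2).
\]
We use four parameters, chosen in this order: $N$ large, $\mu$ small, $\lambda$ large, and $\tau\le1/\lambda$ small. A quantity is $o(1)$ if it can be made arbitrarily small by such a choice. The constants $C$ and those in $O(\cdot)$ may depend on Step 1, but not on these parameters. All error terms are supported in a fixed compact subset of $\Gamma\times\overline I$.

With $\{\cdot\}$ denoting the fractional part, put
\[
\gamma(t)=\gamma_0\Big(\frac{\{Nt\}}\tau\Big),\quad g=\frac{\gamma^m}\tau,\quad H(t)=\int_0^t(g-1)\,dt',\quad\Phi(\theta)=\eta\,\Phi_0\Big(\frac{\{\theta\}}\mu\Big).
\]
The function $g$ has mean $1$, so $|H|\le1/N$. The primitive $\Psi(\theta)=\int_0^\theta\Phi$ is periodic and, like $\Phi$, vanishes for $\{\theta\}>\mu$. In local coordinates on $B_j$ set
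\[
K_j=\frac{\kappa_j}{\mu\tau},\qquad\theta_j=\lambda\big(y-K_j\,k_j\cdot(x-c_jt)\big).
\]
For a $C^1$ function $\alpha(z)$ with $|\alpha|\le1$, to be chosen in Step 4, define
\begin{gather*}
u_1=u+H\,\pa_yA,\qquad u_2=u_1+\sum_i\alpha_i\psi_i,\\
u^*=u_2+\frac\gamma\lambda\sum_jk_j\,\pa_y\big(a_j\Psi(\theta_j)\big).
\end{gather*}
Each increment has zero mean in $y$. Let $v_1,v_2,v^*$ be the corresponding normal velocities. With $\zeta_j=\gamma a_j\Phi(\theta_j)$, we have on $B_j$
\begin{equation}\label{eq:jet}
u^*-u_2=k_j\zeta_j+O(\gamma/\lambda),\qquad v^*-v_2=K_j\zeta_j+O(\gamma/\lambda).
\end{equation}
For fixed $z$, the set of $y$ with $(z,y)\in B_j$ and $\{\theta_j\}\le\mu$ has measure at most $C\mu$. In particular,
\begin{equation}\label{eq:thin}
\int_I|u^*-u_2|\,dy\le C\gamma\mu .
\end{equation}

\medskip\noindent\emph{Step 3: fast derivatives.}
Let $Y$ be one of the finitely many polynomials occurring in $\cT_{\rm id}$, $\cT_e$ and $M$. Then $Y(u^*)-Y(u_2)=\sum_jY_j$, where $Y_j$ is a $C^1$ function of $(z,y,\gamma,H,\alpha,1/\lambda,\theta)$ evaluated at $\theta=\theta_j$. It is $1$-periodic in $\theta$. It vanishes unless $(z,y)\in\supp a_j$, $\gamma>0$ and $\{\theta\}\le\mu$. Its partial derivatives other than $\pa_\theta Y_j$ are bounded by $C$.

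Let $\av\cdot$ denote the mean in $\theta$. The total $y$-derivative of $Y_j$ is $\pa_yY_j+\lambda\pa_\theta Y_j$. Lemma \ref{lem:av}(a), applied to the partial derivative $\pa_yY_j$, gives
\[
J[\lambda\pa_\theta Y_j]=-Y_j-J[\pa_yY_j]=-\big(Y_j-\av{Y_j}\big)+O(d_\lambda\mathbf 1_{\{\gamma>0\}}).
\]
Here $d_\lambda\ge1/\lambda$ is independent of $N$ and $\tau$, and $d_\lambda\to0$ as $\lambda\to\infty$ with $\mu$ fixed. For $\pa\in\{\pa_t,\pa_{x_1},\dots,\pa_{x_n}\}$, the chain rule now yields
\begin{equation}\label{eq:fast}
J\big[\pa\big(Y(u^*)-Y(u_2)\big)\big]=-\sum_j\frac{\pa\theta_j}\lambda\big(Y_j-\av{Y_j}\big)+O\big(\cE+|\nabla_z\alpha|\big),
\end{equation}
where
\[
\cE(t)=\mu\big(1+g+|\gamma'|\big)+\frac{d_\lambda}{\m\tau}\mathbf 1_{\{\gamma>0\}} .
\]
Over a fixed bounded time interval, $\int\cE\,dt\le C(\mu N+d_\lambda/\mu)=o(1)$. Terms of size $O(\gamma)$ or $O(|K_j|\gamma/\lambda)$ are also $O(\cE)$.

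\medskip\noindent\emph{Step 4: restoring the moments.}
We determine $\alpha(z)$ from the $n+1$ equations
\begin{equation}\label{eq:alpha}
M(u_1,u_2)+M(u_2,u^*)=0 .
\end{equation}
Regard $\alpha$ as an independent variable, and let $z$ lie in a compact neighbourhood of $\Gamma'$ in $\cG'$. The first term vanishes at $\alpha=0$, and its $\alpha$-derivative is $\mathbb A(u)+O(|\alpha|+1/N)$. The second term and its $\alpha$-derivative are $O(\gamma\mu)$ by \eqref{eq:thin}.

The contraction principle gives a unique solution in a fixed small ball, and $|\alpha|\le C\gamma\mu$. This solution is $C^1$ by the implicit function theorem. It vanishes outside $\Gamma'$ by uniqueness, and we extend it by zero.

With $\alpha$ frozen, the $z$-derivatives of $M(u_1,u_2)$ are $O(|\alpha|(1+g))$. Those of $M(u_2,u^*)$ are $O(\cE)$, by \eqref{eq:fast} at $y=0$, where $Y_j=\av{Y_j}=0$. Differentiating \eqref{eq:alpha}, we conclude that
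\begin{equation}\label{eq:alphaest}
|\alpha|\le C\gamma\mu,\qquad|\nabla_z\alpha|\le C\cE .
\end{equation}
No $y$-derivative produces a factor $K_j$. Hence
\begin{equation}\label{eq:dy}
|\pa_y(u^*-u_1)|\le C_{\mu,\lambda}\,\gamma\,\mathbf 1_{\Gamma'},
\end{equation}
with $C_{\mu,\lambda}$ independent of $\tau$. The set $\{\gamma>0\}$ occupies at most a fraction $\tau$ of each period. Together with \eqref{eq:jet} and \eqref{eq:thin}, this gives
\begin{equation}\label{eq:small}
|u^*-u|_*\le C_0\eta+o(1),\qquad\sup_z\int_I|u^*-u|\,dy+\|\pa_y(u^*-u)\|_2=o(1).
\end{equation}

\medskip\noindent\emph{Step 5: the production.}
By \eqref{eq:Dstar}, the production belonging to $u_1$ is
\[
D_1=D+(g-1)\Big(D_A-H\int_I|\pa_yA|^2dy\Big)+O(1/N).
\]
Since $\int_I|\pa_yA|^2dy\le C\chi^2$, inequalities \eqref{eq:A2} give $D_1\ge\frac c2(1+\chi g)$ on $\supp\chi$ for large $N$. Equation \eqref{eq:alpha} says that $M(u_1,u^*)\equiv0$. Hence \eqref{eq:Dstar} and \eqref{eq:dy} imply
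\[
|D^*-D_1|\le C_{\mu,\lambda}\,\gamma\,\mathbf 1_{\Gamma'}\le C_{\mu,\lambda}\,\tau^{1/m}(1+g)\,\mathbf 1_{\Gamma'} .
\]
The function $\chi$ has a positive minimum on $\Gamma'$. It follows that $D^*>0$ on $\cG$ for small $\tau$, so we have constructed a modification. Lemma \ref{lem:av}(b) gives $\|D^*\|\le\|D\|+o(1)$.

\medskip\noindent\emph{Step 6: the fluxes.}
Let $\varrho$ be $e$ or a coordinate function. By \eqref{eq:alphaest},
\begin{equation}\label{eq:T1}
\cT_\varrho(u,u_2)=-(g-1)J[\varrho'(u)\cdot\pa_yA]+O\big(\cE+(1+g)/N\big).
\end{equation}
The leading term equals $(g-1)A$ in $\cT_{\rm id}$ and $(g-1)(u\cdot A+\Xi_A)$ in $\cT_e$.

For the jets, let $P_j$ be the function $Y_j$ belonging to $Y=\varrho$. Define $W_j$ to be zero outside $B_j$, and in $B_j$ set
\begin{align*}
W_j&=\varrho(u^*)\,k_j\cdot(u^*-c_j)-\varrho(u_2)\,k_j\cdot(u_2-c_j)\\
&=\zeta_j\,\varrho(u_2+k_j\zeta_j)+P_j\,k_j\cdot(u_2-c_j)+O(\gamma/\lambda).
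\end{align*}
We have $\pa_t\theta_j=\lambda K_j\,k_j\cdot c_j$ and $\nabla\theta_j=-\lambda K_jk_j$. Thus \eqref{eq:jet} and \eqref{eq:fast} give
\begin{align}
\cT_\varrho(u_2,u^*)&=\sum_jK_j\big(\zeta_j\varrho(u^*)-W_j+\av{W_j}\big)+O(\cE)\notag\\
&=\sum_jK_j\av{\zeta_j\,\varrho(u_2+k_j\zeta_j)}\notag\\
&\qquad-\sum_jK_j\big(P_j-\av{P_j}\big)\,k_j\cdot(u_2-c_j)+O(\cE).\label{eq:T2}
\end{align}
Lemma \ref{lem:av} shows that
\begin{equation}\label{eq:vj}
\big\|K_j\big(|\zeta_j|+\av{|\zeta_j|}\big)\big\|\le C_0\eta|\kappa_j|\,\|a_j\|+o(1).
\end{equation}
Moreover, $|P_j|\le C_0(1+|u|)|\zeta_j|+O(\gamma/\lambda)$, and $u_2-u=o(1)$ uniformly. By \eqref{eq:box2}, the last sum in \eqref{eq:T2} has norm at most $C_0\ep+o(1)$. In $\cT_{\rm id}$ the factor $1+|u|$ is absent from the bound on $P_j$, so there the same estimate holds even after multiplication by $u$.

The first sum in \eqref{eq:T2} is computed from $\av{\zeta_j}=0$ and
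\[
K_j\av{\zeta_j^2}=\frac{\gamma^2}\tau\eta^2\kappa_ja_j^2,\qquad\frac12K_j\av{\zeta_j^3}=(m-2)\,g\,\eta^3\kappa_ja_j^3 .
\]
Put $V=\eta^2\sum_j\kappa_ja_j^2k_j$. The first sum equals $\tau^{-1}\gamma^2V$ in $\cT_{\rm id}$. In $\cT_e$ it equals $\tau^{-1}\gamma^2V\cdot u_2+(m-2)g\,\eta^3\sum_j\kappa_ja_j^3$.

The viscous terms and the force term in \eqref{eq:Rstar} and \eqref{eq:Sstar} have norm $o(1)$ by \eqref{eq:small}. Adding \eqref{eq:T1} and \eqref{eq:T2}, we obtain
\begin{align}
R^*&=R-A+gA+\tau^{-1}\gamma^2V+r_1,\label{eq:final1}\\
S^*-u\cdot R^*&=\Xi-\Xi_A+g\Big(\Xi_A+(m-2)\eta^3\sum_j\kappa_ja_j^3\Big)+r_2,\label{eq:final2}
\end{align}
with $\|r_1\|+\|r_2\|\le C_0\ep+o(1)$. The left side of \eqref{eq:final2} differs from $\Xi^*$ by $(u^*-u)\cdot R^*$. This difference also has norm at most $C_0\ep+o(1)$. To see this, use the first bound in \eqref{eq:small} against $R-A+r_1$, and the second against $gA+\tau^{-1}\gamma^2V$.

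It remains to apply Lemma \ref{lem:av}(b), \eqref{eq:A1} and \eqref{eq:box1}. If $m=2$, then $gA+\tau^{-1}\gamma^2V=g(A+V)$ and $\|A+V\|<\ep$. Therefore
\[
\|R^*\|\le C_0\ep+o(1),\qquad\|\Xi^*\|\le\|\Xi\|+C_0\ep+o(1).
\]
If $m=3$, the bracket in \eqref{eq:final2} has norm less than $\ep$, and $\|V\|\le\eta^{-1}(\|\Xi\|+2\ep)$. Therefore
\[
\|\Xi^*\|\le C_0\ep+o(1),\qquad\|R^*\|\le\|R\|+C_0\eta^{-1}(\|\Xi\|+\ep)+o(1).
\]
In both cases $v_2-v=O(\cE+1/N)$, so \eqref{eq:jet} and \eqref{eq:vj} give
\[
\|v^*-v\|\le C_0\eta^{1-m}\big(\|A^{(m)}\|+\ep\big)+o(1).
\]
Together with \eqref{eq:small} and Step 5, these are the required estimates.\qed

\section{Energy balance and proofs of the main results}\label{sec:en}

\begin{proof}[Proof of Theorem \ref{thm:P}]
Apply Theorem \ref{thm:abs} to the subsolution of Section \ref{sec:refP}. Both $\bar u-U$ and $u-\bar u$ are continuous in $z$, up to $t=0$, with values in $L^1(I)\cap C_0(\overline I)$. Hence so is $u-U$.

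By \eqref{eq:P}, we have $\pa_te(U)+U\cdot(F+\nabla e(U))=0$. With $\bar E=e(\bar u)-e(U)$, equation \eqref{eq:subenergy} becomes
\[
\pa_t\bar E+\diver(\bar E\bar u)+(F+\nabla e(U))\cdot(\bar u-U)+|\pa_y\bar u|^2=\pa_y\big(\bar S+\bar u\cdot\pa_y\bar u-\bar E\bar v\big).
\]
The last bracket equals $\bar D$ at $y=0$. It tends to zero as $y\to\infty$, locally uniformly in $z$. So the left side of \eqref{eq:column}, evaluated at $\bar u$, equals $-\bar D$. Adding \eqref{eq:abscol} and using $\int_I(u-\bar u)\,dy=0$ proves \eqref{eq:column}.

If $u_0\not\equiv0$, then $u_0\not\equiv U(0,\cdot)$, because $u_0$ vanishes on the wall. Thus $w$, and with it $\bar D$, is non-zero at arbitrarily small positive times. The last assertion of Theorem \ref{thm:abs} applies for every $T$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:H}]
Apply Theorem \ref{thm:abs} to the subsolution of Section \ref{sec:refH}. The field $\int_Iu\,dy=\int_I\bar u\,dy$ is divergence free, so $\int_\Omega\nabla p\cdot u=0$. Taking $\xi=\xi(t)$ in \eqref{eq:wlee} and using the continuity of $u$ gives \eqref{eq:global}. If $u_0\not\equiv0$, then $\bar D$ is non-zero at arbitrarily small positive times, and non-uniqueness follows as before.
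\end{proof}

\section{Appendix}\label{sec:app}

\subsection{The linear boundary layer}

\begin{lem}\label{lem:heat}
Let $U,u_0$ be as in Theorem \ref{thm:P}, and let $\Lambda\ge0$ be smooth on $[0,\infty)$. Then \eqref{eq:lin} has a solution with the following properties.
\begin{itemize}
\item $w$ and $\nabla w$ are continuous on $[0,\infty)\times\overline\Omega$ and are $O((1+y)^{-2})$ on each $Q_T$.
\item $\pa_tw$, $\pa_yw$ and $\pa_y^2w$ are continuous on $\Gamma\times\overline I$. Moreover, $\pa_yw\in L^2(Q_T)$, and $\pa_yw=O((1+y)^{-2})$ locally uniformly in $z\in\Gamma$.
\item $|\nabla w|\le C_1(t)(1+y)^{-1}$, where $C_1$ is locally bounded and independent of $\Lambda$.
\end{itemize}
\end{lem}

\begin{proof}
Let $X(t,a)$ be the flow of $U$. Let $Z(t,a)$ be the fundamental matrix of the linear system $\dot\xi=-\xi\cdot\nabla U-\xi\diver U$ along $X(\cdot,a)$. Writing $w(t,X(t,a),y)=Z(t,a)W(t,a,y)$ turns \eqref{eq:lin} into
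\[
\pa_tW+\Lambda\pa_y(yW)=2\pa_y^2W,\qquad W|_{y=0}=-Z^{-1}U(t,X),
\]
with the same initial datum and with $a$ as a parameter. Let $L(t)=\exp\int_0^t\Lambda$. The substitution
\[
W(t,a,y)=L^{-1}\widehat W\Big(2\int_0^tL^{-2},\,a,\,y/L\Big)
\]
reduces this to the heat equation on the half-line.

The boundary data are smooth. The initial data are continuous, are $O((1+y)^{-2})$, and match the boundary data at the corner. The same holds after one differentiation in $a$. The first two properties follow from the heat kernel representation, local parabolic regularity and the $L^2$ energy estimate.

For the third, let $\beta=\exp(4t)(1+y)^{-1}$. Then
\[
\pa_t\beta+\Lambda\pa_y(y\beta)-2\pa_y^2\beta=\beta\Big(4+\frac\Lambda{1+y}-\frac4{(1+y)^2}\Big)\ge0 .
\]
By the maximum principle, each component of $W$ and $\nabla_aW$ is bounded in modulus by $C_T\beta$ on $Q_T$. The constant $C_T$ depends only on the initial and boundary data of $W$. These data, as well as $X$ and $Z$, are independent of $\Lambda$.
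\end{proof}

\subsection{The hydrostatic Stokes problem}

\begin{lem}\label{lem:stokes}
Let $u_0$ be as in Theorem \ref{thm:H}. The problem
\[
\pa_t\tilde u-\pa_y^2\tilde u+\nabla\tilde p=0,\quad\diver\int_0^1\tilde u\,dy=0,\quad\tilde u|_{y=0,1}=0,\quad\tilde u|_{t=0}=u_0
\]
has a solution with $\tilde u\in C^1(\Gamma\times[0,1])$, $\nabla\tilde p\in C(\Gamma)$ and $\tilde p\in L^2_{loc}([0,\infty);H^{s+1}(\T^n))$. Both $\tilde u$ and $\nabla\tilde u$ are bounded and continuous on $[0,\infty)\times\overline\Omega$.
\end{lem}

\begin{proof}
Let $\mathcal V$ be the space of fields in $H^s(\T^n;H_0^1(0,1))$ with divergence-free mean in $y$, and let $\mathcal H$ be its closure in $H^s(\T^n;L^2(0,1))$. The closed form $\|\pa_yu\|^2_{H^sL^2}$ on $\mathcal V$ generates a self-adjoint semigroup on $\mathcal H$. By the spectral theorem, the orbit $\tilde u$ of $u_0$ is bounded and continuous in $\mathcal V$, is smooth in $\mathcal V$ for $t>0$, and has $\pa_t\tilde u\in L^2(0,\infty;\mathcal H)$.

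Powers of $1-\Delta_x$ preserve the smooth fields in $\mathcal V$. Hence $f=\pa_y^2\tilde u-\pa_t\tilde u$ annihilates all fields in $\mathcal V\cap C_c^\infty(\Omega)$. Testing with fields of zero mean in $y$ shows that $f$ is independent of $y$.

Fix $\rho\in C_c^\infty(0,1)$ with $\int\rho=1$. Testing with $\rho(y)$ times a divergence-free field on $\T^n$ shows that $f=\nabla\tilde p$, and
\[
\nabla\tilde p=-\int_0^1(\rho\,\pa_t\tilde u+\rho'\,\pa_y\tilde u)\,dy .
\]
The stated regularity follows from this formula, from $\pa_y^2\tilde u=\pa_t\tilde u+\nabla\tilde p$, and from the Sobolev embedding with $s>1+n/2$.
\end{proof}

\subsection{Periodic averaging}

\begin{lem}\label{lem:av}
{\rm(a)} Let $Y(b,y,\theta)$ be continuous and $1$-periodic in $\theta$, with $b$ in a compact set. Assume that $Y$ vanishes for $y$ outside a compact subset of $I$. Then, uniformly in $b$, $y$ and $\theta_0\in\R$,
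\[
\int_y^{\sup I}\big(Y(b,y',\lambda y'+\theta_0)-\av Y(b,y')\big)\,dy'\to0\qquad\text{as }\lambda\to\infty .
\]
{\rm(b)} Let $f\in C_c(\R)$. Then $\int g_Nf\to\int f$ as $N\to\infty$, uniformly over all non-negative $1/N$-periodic functions $g_N$ with mean $1$.
\end{lem}

\begin{proof}
Split the range of integration into periods and freeze the slow variable on each of them. The error is controlled by the modulus of continuity of $Y$ or $f$. In (a), the incomplete periods contribute $O(1/\lambda)$.
\end{proof}

\end{document}
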